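\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath}

\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\ffi{\varphi}
\newcommand{\norm}[1]{{\left\|{#1}\right\|}}
\newcommand{\scal}[1]{{\left\langle{#1}\right\rangle}}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmN}{Theorem (Nazarov \cite{Na})}
\newtheorem*{defin}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Nazarov's uncertainty principle in the plane and beyond]{Nazarov's uncertainty principle: the sharp exponent in the plane and bounds in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $C$ such that, for $d\geq2$, for all sets $S,\Sigma\subset\R^d$ of finite measure and all $f\in L^2(\R^d)$,
$$
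\int_{\R^d}|f(x)|^2\dd x\leq 2e^{C\sqrt{|S||\Sigma|}}\left(\int_{\R^d\setminus S}|f(x)|^2\dd x+\int_{\R^d\setminus\Sigma}|\widehat f(\xi)|^2\dd\xi\right).
$$
For general sets, the best exponent known so far was $|S||\Sigma|$. In the plane the new exponent is optimal, and this proves the case $d=2$ of the conjecture, stated by Jaming, that the right exponent is $(|S||\Sigma|)^{1/d}$. For $d\geq3$ we obtain the conjectured exponent up to a logarithmic factor that depends on the shape of only one of the sets, and with no loss for a class of pairs that includes hyperbolic crosses.
\end{abstract}

\maketitle

\section{Introduction}

A function and its Fourier transform cannot both be concentrated on small sets. This paper is about the quantitative form of this principle when the size of a set is its Lebesgue measure. Other forms are described in the book \cite{HJ} and in the surveys \cite{FS,BD}.

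Let us fix the notation. All sets are Borel sets, $|S|$ is the measure of $S$, $S^c$ its complement and $\chi_S$ its characteristic function. The norm of $L^2(\R^d)$ is written $\norm{\cdot}$, and the Fourier transform is the unitary operator given on integrable functions by
$$
\widehat f(\xi)=\int_{\R^d}f(x)e^{-2i\pi\scal{x,\xi}}\dd x.
$$

\begin{defin}
For $S,\Sigma\subset\R^d$, let $C(S,\Sigma)\in(0,+\infty]$ be the best constant in the inequality
$$
\norm{f}^2\leq C(S,\Sigma)\left(\int_{S^c}|f(x)|^2\dd x+\int_{\Sigma^c}|\widehat f(\xi)|^2\dd\xi\right),\qquad f\in L^2(\R^d).
$$
When it is finite, $(S,\Sigma)$ is called a strong annihilating pair.
\end{defin}

Two sets of finite measure always form such a pair. This goes back to Benedicks \cite{Be} and to Amrein and Berthier \cite{AB}. In dimension one, Nazarov \cite{Na} found the right order of the constant, $C(S,\Sigma)\leq Ce^{C|S||\Sigma|}$. Jaming \cite{Ja} carried Nazarov's random periodization over to $\R^d$ and combined it with the Tur\'an lemma of Fontes-Merz \cite{FM}. He obtained
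\begin{equation}\label{eq:jaming}
C(S,\Sigma)\leq C_d\exp\Bigl(C_d\min\bigl(|S||\Sigma|,\ |S|^{1/d}w(\Sigma),\ w(S)|\Sigma|^{1/d}\bigr)\Bigr),
\end{equation}
where $w$ is the mean width, that is, the average measure of the orthogonal projections on lines. The same paper states the bound that one expects from the example of a Gaussian and two balls:
\begin{equation}\label{eq:conj}
C(S,\Sigma)\leq C_d\exp\bigl(C_d(|S||\Sigma|)^{1/d}\bigr).
\end{equation}
This follows from \eqref{eq:jaming} when one of the sets is convex (see \cite{GJ}). Fourier restriction estimates give better constants for certain special sets \cite{IJM,GY}. For arbitrary sets, as far as we know, the exponent $|S||\Sigma|$ has not been lowered in any dimension. Our main result is the following.

\begin{thmA}
There is an absolute constant $C$ such that, for every $d\geq2$ and all sets $S,\Sigma\subset\R^d$ of finite measure,
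$$
C(S,\Sigma)\leq 2\exp\bigl(C\sqrt{|S||\Sigma|}\bigr).
$$
In particular, \eqref{eq:conj} is true for $d=2$.
\end{thmA}

In the plane only the values of the constants can be improved. Indeed, if $S=\Sigma$ is a disc centered at $0$, the function $e^{-\pi|x|^2}$ gives $C(S,\Sigma)\geq\frac12\exp\bigl(2\sqrt{|S||\Sigma|}\bigr)$.

For $d\geq3$ we do not prove \eqref{eq:conj} for arbitrary sets, but we have two further results in its direction. The first one replaces the mean width by a logarithm. For a set $S$ with $0<|S|<\infty$, let $\varpi(S)$ be the infimum of the measures of the sets $T(A_1\times\cdots\times A_d)$ that contain $S$, where $T\in GL_d(\R)$ and $A_1,\ldots,A_d\subset\R$ are arbitrary. Put
$$
L(S)=\log\frac{e\,\varpi(S)}{|S|}\in[1,+\infty].
$$
Define also $\gamma_1=0$ and $\gamma_d=\gamma_{\lfloor d/2\rfloor}+\gamma_{\lceil d/2\rceil}+d-2$. Thus $\gamma_2=0$, $\gamma_3=1$, $\gamma_4=2$ and, by induction, $\gamma_d\leq d\log_2d$.

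\begin{thmB}
For every $d\geq3$ there is a constant $C_d$ such that, for all sets $S,\Sigma\subset\R^d$ of finite positive measure,
$$
C(S,\Sigma)\leq2\exp\Bigl(C_d\,(|S||\Sigma|)^{1/d}\min\bigl(L(S),L(\Sigma)\bigr)^{\gamma_d/d}\Bigr).
$$
\end{thmB}

So \eqref{eq:conj} holds as soon as one of the sets is a product of arbitrary subsets of $\R$. It holds up to a power of $\log(2+|S||\Sigma|)$ as soon as one of the sets has density at least $(2+|S||\Sigma|)^{-N}$ in some cube, with $N$ fixed. Moreover $\varpi(S)\leq w(S)^d$ (see Section \ref{sec:rem}), so that Theorems A and B improve each of the three terms in \eqref{eq:jaming}.

The logarithm in Theorem B counts the scales that occur among the slices of a set. The simplest sets with many such scales are the hyperbolic crosses, and for these we can remove it. Call a Borel function $\ffi:\R\to[0,\infty)$ a \emph{gauge} if $|\{\ffi\leq r\}|\leq2r$ for all $r>0$. The basic example is $\ffi(x)=|x|$.

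\begin{thmC}
There is an absolute constant $C$ with the following property. Let $\ffi_1,\ldots,\ffi_d$ and $\psi_1,\ldots,\psi_d$ be gauges, let $a,b>0$, and suppose that
$$
S\subset\{x:\ \ffi_1(x_1)\cdots\ffi_d(x_d)\leq a\},\qquad
\Sigma\subset\{\xi:\ \psi_1(\xi_1)\cdots\psi_d(\xi_d)\leq b\}.
$$
Then $C(S,\Sigma)\leq\exp\bigl(Cd\,(1+(ab)^{1/d})\bigr)$.
\end{thmC}

Here the sets may have infinite measure. Say that $S$ is \emph{solid} if, with each point $x$, it contains the box $\prod_i[-|x_i|,|x_i|]$. Then $|x_1\cdots x_d|\leq2^{-d}|S|$ on $S$. Hence Theorem C proves \eqref{eq:conj} in every dimension for pairs of solid sets.

Sublevel sets of quadratic forms, planar hyperbolic crosses among them, were studied by Shubin, Vakilian and Wolff \cite{SVW} and by Bonami and Demange \cite{BD,De2}. Demange \cite{De1} treated thin sets adapted to the level sets of $|x_1|^{\alpha_1}\cdots|x_d|^{\alpha_d}$. To our knowledge, the strong annihilation results for such sets require a smallness condition, whereas $ab$ is arbitrary in Theorem C. For the thin sets of \cite{SVW}, smallness cannot be dropped \cite{WW}.

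The proofs use Nazarov's one-dimensional theorem and are otherwise elementary. There is no periodization. In the plane, we take the Fourier transform $F$ of $f$ in the first variable only. The slices of $S$ then constrain the rows of $F$, and the slices of $\Sigma$ constrain its columns. We apply Nazarov's theorem to every row and every column, and add the resulting inequalities with suitable weights. The cost is of order $|\Sigma|/\mu+\mu|S|$, where $\mu>0$ is a free parameter. Induction on the dimension through slices was used for trigonometric polynomials in \cite{FM}, and the matching of dyadic scales in space and frequency is in the spirit of \cite{SVW}.

Section 2 contains the slicing argument. In Section 3 we construct the one-dimensional frame needed for Theorem C. The three theorems are proved in Section 4.

\section{Slicing}

\subsection{Preliminaries}\ \\
We rely on the following result.

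\begin{thmN}
There is a constant $C_0\geq1$ such that $C(S,\Sigma)\leq C_0e^{C_0|S||\Sigma|}$ for all sets $S,\Sigma\subset\R$ of finite measure.
\end{thmN}

We will use it at infinitely many scales, so the factor $C_0$ in front of the exponential has to be removed. This is the purpose of the next definition.

\begin{defin}
For $S,\Sigma\subset\R^d$, let $\kappa(S,\Sigma)$ be the least $\kappa\geq0$ such that, for every $g\in L^2(\R^d)$,
\begin{align}
\norm{g}^2&\leq e^\kappa\left(2\int_{S^c}|g|^2+\int_{\Sigma^c}|\widehat g|^2\right),\label{eq:k1}\\
\norm{g}^2&\leq e^\kappa\left(\int_{S^c}|g|^2+2\int_{\Sigma^c}|\widehat g|^2\right).\label{eq:k2}
\end{align}
If there is no such $\kappa$, we set $\kappa(S,\Sigma)=+\infty$.
\end{defin}

Clearly
\begin{equation}\label{eq:compare}
C(S,\Sigma)\leq2e^{\kappa(S,\Sigma)}\qquad\mbox{and}\qquad\kappa(S,\Sigma)\leq\max\bigl(0,\log C(S,\Sigma)\bigr).
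\end{equation}
Both quantities are symmetric in $S$ and $\Sigma$, because the Fourier transform of $\overline{\widehat g}$ is $\overline g$. They do not change when $(S,\Sigma)$ is replaced by $(TS,{}^tT^{-1}\Sigma)$ with $T\in GL_d(\R)$.

\begin{lemma}\label{lem:small}
Let $S,\Sigma\subset\R^d$.
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item If one of the sets has measure zero, then $\kappa(S,\Sigma)=0$, whatever the other set is.
\item If $|S||\Sigma|\leq1/4$, then $\kappa(S,\Sigma)\leq4|S||\Sigma|$.
\item There is an absolute constant $B\geq4$ such that $\kappa(S,\Sigma)\leq B|S||\Sigma|$ when $d=1$ and both sets have finite measure.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. Put $t=|S||\Sigma|$. By the Cauchy--Schwarz inequality, $|\widehat{\chi_Sg}|\leq|S|^{1/2}\norm{g}$, so that
\begin{equation}\label{eq:HS}
\bigl\|\chi_\Sigma\,\widehat{\chi_Sg}\bigr\|\leq\sqrt t\,\norm{g}.
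\end{equation}
Therefore $\norm{\chi_\Sigma\widehat g}\leq\sqrt t\norm{g}+\norm{\chi_{S^c}g}$ and
$$
\norm{g}^2\leq2t\norm{g}^2+2\int_{S^c}|g|^2+\int_{\Sigma^c}|\widehat g|^2.
$$
For $t\leq1/4$ we have $(1-2t)^{-1}\leq e^{4t}$, which gives \eqref{eq:k1} with $\kappa=4t$. Inequality \eqref{eq:k2} follows by symmetry, and (ii) is proved. If $d=1$ and $t\geq1/4$, Nazarov's theorem and \eqref{eq:compare} give $\kappa(S,\Sigma)\leq(4\log C_0+C_0)t$. With (ii), this proves (iii).
\end{proof}

We will also use that, for a measurable function $h\geq0$,
\begin{equation}\label{eq:layer}
\sum_{j\in\Z}2^{-j}\bigl|\{h>2^{-j}\}\bigr|=\int\sum_{j:\,2^{-j}<h(x)}2^{-j}\dd x\leq2\int h(x)\dd x.
\end{equation}

\subsection{The Slicing Lemma}\ \\
Let $d=k+l$ with $k,l\geq1$. For $S,\Sigma\subset\R^k\times\R^l$, $v\in\R^l$ and $u\in\R^k$, define the slices
$$
S_v=\{y\in\R^k:\ (y,v)\in S\},\qquad\Sigma^u=\{\eta\in\R^l:\ (u,\eta)\in\Sigma\}.
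$$
Note that the two sets are sliced in complementary directions.

\begin{lemma}[Slicing Lemma]\label{lem:slice}
Let $I=\Z\cup\{+\infty\}$. Let $(U_j)_{j\in I}$ and $(V_j)_{j\in I}$ be partitions, up to null sets, of $\R^k$ and $\R^l$ respectively, with empty parts allowed. Write $U_{<j}=\bigcup_{i<j}U_i$ and $V_{\leq j}=\bigcup_{i\leq j}V_i$. Suppose that the numbers $\sigma_j,\tau_j\geq0$ satisfy, for each $j\in I$,
$$
\kappa(S_v,U_{<j})\leq\sigma_j\quad\mbox{for }v\in V_j,\qquad
\kappa(V_{\leq j},\Sigma^u)\leq\tau_j\quad\mbox{for }u\in U_j.
$$
Then
$$
C(S,\Sigma)\leq2\exp\sum_{j\in I}(\sigma_j+\tau_j).
$$
\end{lemma}

\begin{proof}
We may assume that $W=\exp\sum_{j\in I}(\sigma_j+\tau_j)$ is finite. Let $f\in L^2(\R^d)$ and let $F$ be its Fourier transform in the first $k$ variables. For almost every $v$, the function $F(\cdot,v)$ is the Fourier transform of $f(\cdot,v)$. For almost every $u$, the function $\widehat f(u,\cdot)$ is the Fourier transform of $F(u,\cdot)$. Set
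$$
m_{ij}=\int_{U_i\times V_j}|F|^2,\qquad
a_j=\int_{(\R^k\times V_j)\setminus S}|f|^2,\qquad
b_i=\int_{(U_i\times\R^l)\setminus\Sigma}|\widehat f|^2,
$$
so that $\sum_{i,j}m_{ij}=\norm{f}^2$.

Apply \eqref{eq:k1} to $f(\cdot,v)$ and the pair $(S_v,U_{<j})$, and integrate over $v\in V_j$. This gives
\begin{equation}\label{eq:row}
\sum_{i\in I}m_{ij}\leq e^{\sigma_j}\Bigl(2a_j+\sum_{i:\,i\geq j}m_{ij}\Bigr).
\end{equation}
Apply \eqref{eq:k2} to $F(u,\cdot)$ and the pair $(V_{\leq i},\Sigma^u)$, and integrate over $u\in U_i$. This gives
\begin{equation}\label{eq:col}
\sum_{j\in I}m_{ij}\leq e^{\tau_i}\Bigl(2b_i+\sum_{j:\,j>i}m_{ij}\Bigr).
\end{equation}

Now introduce the weights
$$
p_j=\exp\sum_{n<j}(\sigma_n+\tau_n),\qquad q_j=e^{\sigma_j}p_j.
$$
They satisfy $1\leq p_j\leq q_j\leq e^{\tau_j}q_j\leq W$, and
\begin{equation}\label{eq:weights}
q_j\leq q_i\quad\mbox{if }i\geq j,\qquad e^{\tau_i}q_i\leq p_j\quad\mbox{if }j>i.
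\end{equation}
Multiply \eqref{eq:row} by $p_j$ and \eqref{eq:col} by $q_i$, and add all these inequalities. With \eqref{eq:weights} we obtain
$$
\sum_{i,j}(p_j+q_i)m_{ij}\leq2W\Bigl(\sum_ja_j+\sum_ib_i\Bigr)+\sum_{i\geq j}q_im_{ij}+\sum_{j>i}p_jm_{ij}.
$$
The weights are bounded, so every sum is finite and we may subtract the last two. What remains on the left is
$$
\sum_{i\geq j}p_jm_{ij}+\sum_{j>i}q_im_{ij}\geq\sum_{i,j}m_{ij}=\norm{f}^2.
$$
Since $\sum_ja_j=\int_{S^c}|f|^2$ and $\sum_ib_i=\int_{\Sigma^c}|\widehat f|^2$, the lemma follows.
\end{proof}

\section{A Frame Lemma}

This section is needed only for Theorem C. Throughout it, $C$ denotes absolute constants that may change from line to line.

\subsection{Almost orthogonality}\ \\
Fix two gauges $\ffi,\psi$ and a number $K\geq1$. For $j\in\Z$, define orthogonal projections on $L^2(\R)$ by
$$
P_jg=\chi_{\{\ffi\leq2^j\}}\,g,\qquad\widehat{Q_jg}=\chi_{\{\psi\leq K2^{-j}\}}\,\widehat g.
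$$
The $P_j$ increase with $j$ and the $Q_j$ decrease. Moreover $P_j$ tends strongly to the identity $\mathrm{Id}$ as $j\to+\infty$, and to $0$ as $j\to-\infty$. By \eqref{eq:HS},
\begin{equation}\label{eq:PQ}
\norm{P_iQ_j}=\norm{Q_jP_i}\leq2\sqrt K\,2^{(i-j)/2}.
\end{equation}

\begin{lemma}\label{lem:orth}
For $g\in L^2(\R)$ and every integer $n\geq0$,
$$
\sum_{j\in\Z}\norm{Q_jP_{j+1}g}^2\leq CK\norm{g}^2,\qquad
\sum_{j\in\Z}\norm{P_{j+1-n}Q_jg}^2\leq CK2^{-n}\norm{g}^2.
$$
\end{lemma}

\begin{proof}
We use the standard Cotlar--Schur argument. If bounded operators $A_j$ satisfy $\sup_i\sum_j\|A_iA_j^*\|\leq M$, then, for finitely supported sequences $(h_j)$,
$$
\Bigl\|\sum_jA_j^*h_j\Bigr\|^2\leq\sum_{i,j}\|A_iA_j^*\|\,\|h_i\|\,\|h_j\|\leq M\sum_j\|h_j\|^2.
$$
By duality, $\sum_j\norm{A_jg}^2\leq M\norm{g}^2$. Since $\|A_iA_j^*\|$ is symmetric in $i$ and $j$, it is enough to estimate it for $i\leq j$.

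For $A_j=Q_jP_{j+1}$ we have $A_iA_j^*=Q_iP_{i+1}Q_j$, whose norm is at most $\sqrt{8K}\,2^{(i-j)/2}$ by \eqref{eq:PQ}. For $A_j=P_{j+1-n}Q_j$ we have $A_iA_j^*=(P_{i+1-n}Q_j)(Q_jP_{j+1-n})$, whose norm is at most $8K2^{-n}2^{(i-j)/2}$.
\end{proof}

\subsection{Construction of the frame}\ \\
We now build a wavelet-like system in which each element vanishes exactly on a prescribed set in space and on a prescribed set in frequency.

\begin{lemma}[Frame Lemma]\label{lem:frame}
There are bounded operators $T_{j,n}$ on $L^2(\R)$, indexed by $j\in\Z$ and $n\geq0$, such that $T_{j,n}P_j=T_{j,n}Q_j=0$ and
$$
\norm{g}^2\leq\sum_{j,n}\norm{T_{j,n}g}^2\leq e^{CK}\norm{g}^2\qquad\mbox{for all }g\in L^2(\R).
$$
\end{lemma}

\begin{proof}
\emph{Step 1: oblique projections.} Let $G_j=P_{j+1}Q_j$. The product of the measures of the two sets involved is at most $8K$. By Lemma \ref{lem:small} (iii) and \eqref{eq:k1}, every $g$ in the range of $P_{j+1}$ satisfies $\norm{g}^2\leq e^{8BK}\norm{g-Q_jg}^2$. Hence $\norm{G_j}^2\leq1-e^{-8BK}$, and $\mathrm{Id}-G_j$ is invertible with $\|(\mathrm{Id}-G_j)^{-1}\|\leq2e^{8BK}$. Define
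$$
\pi_j=(\mathrm{Id}-G_j)^{-1}P_{j+1}(\mathrm{Id}-Q_j),\qquad E_j=P_{j+1}-\pi_j.
$$
Then
\begin{equation}\label{eq:pi}
\pi_jP_{j+1}=P_{j+1},\qquad\pi_jQ_j=0,\qquad P_{j+1}\pi_j=\pi_j,
\end{equation}
where the last identity comes from the Neumann series. From $(\mathrm{Id}-G_j)\pi_j=P_{j+1}-G_j$ we also get
\begin{equation}\label{eq:E}
(\mathrm{Id}-G_j)E_j=G_j-P_{j+1}Q_jP_{j+1},\qquad E_j=G_j(\mathrm{Id}-\pi_j).
\end{equation}

\emph{Step 2: size of $E_j$.} The first identity in \eqref{eq:E} and Lemma \ref{lem:orth} give
\begin{equation}\label{eq:E0}
\sum_j\norm{E_jg}^2\leq e^{CK}\norm{g}^2.
\end{equation}
The second identity gives, for $n\geq0$,
$$
P_{j+1-n}E_jg=P_{j+1-n}Q_jg-P_{j+1-n}Q_j\bigl(Q_jP_{j+1}g-E_jg\bigr).
$$
We have $\norm{P_{j+1-n}Q_j}^2\leq8K2^{-n}$ by \eqref{eq:PQ}. Lemma \ref{lem:orth} and \eqref{eq:E0} thus yield
\begin{equation}\label{eq:En}
\sum_j\norm{P_{j+1-n}E_jg}^2\leq e^{CK}2^{-n}\norm{g}^2.
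\end{equation}

\emph{Step 3: the frame.} Put
$$
\Delta_j=P_{j+1}-P_j,\qquad D_j=\pi_j-\pi_{j-1}=\Delta_j-E_j+E_{j-1},\qquad T_{j,n}=2^{1+n/4}\Delta_{j-n}D_j.
$$
By \eqref{eq:pi}, $\pi_jP_j=\pi_{j-1}P_j=P_j$ and $\pi_jQ_j=\pi_{j-1}Q_j=0$. Hence $D_jP_j=D_jQ_j=0$, and the same holds for $T_{j,n}$.

The $\Delta_j$ are mutually orthogonal projections with sum $\mathrm{Id}$. So $\sum_j\norm{T_{j,0}g}^2\leq e^{CK}\norm{g}^2$ by \eqref{eq:E0}. For $n\geq1$ we have $\Delta_{j-n}\Delta_j=0$, and therefore
$$
\norm{\Delta_{j-n}D_jg}\leq\norm{P_{j+1-n}E_jg}+\norm{P_{j+1-n}E_{j-1}g}.
$$
Using \eqref{eq:En} for $n$ and for $n-1$, we find $\sum_j\norm{T_{j,n}g}^2\leq e^{CK}2^{-n/2}\norm{g}^2$. Summing over $n$ gives the upper bound.

By \eqref{eq:E0}, $E_jg\to0$ as $|j|\to\infty$. Thus $\pi_jg\to g$ as $j\to+\infty$ and $\pi_jg\to0$ as $j\to-\infty$, which means that $g=\sum_jD_jg$ in $L^2(\R)$. By \eqref{eq:pi}, $D_j=P_{j+1}D_j$, so that $\Delta_iD_j=0$ for $j<i$. Consequently
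$$
\Delta_ig=\sum_{n\geq0}2^{-1-n/4}\,T_{i+n,n}g.
$$
Since $\sum_{n\geq0}2^{-2-n/2}<1$, the Cauchy--Schwarz inequality gives $\norm{\Delta_ig}^2\leq\sum_n\norm{T_{i+n,n}g}^2$. Summing over $i$ gives the lower bound.
\end{proof}

\section{Conclusion}

Whenever a splitting $\R^d=\R^k\times\R^l$ has been chosen, we write
$$
\alpha(v)=|S_v|,\qquad\beta(u)=|\Sigma^u|.
$$
By Fubini's theorem, $\int\alpha=|S|$ and $\int\beta=|\Sigma|$.

\subsection{Proof of Theorem A}\ \\
Let $B$ be the constant of Lemma \ref{lem:small}. We show by induction on $d$ that
\begin{equation}\label{eq:linear}
\kappa(S,\Sigma)\leq169B\,|S||\Sigma|
\end{equation}
for all $S,\Sigma\subset\R^d$ of finite measure. The theorem will be obtained in the course of the induction step.

For $d=1$, \eqref{eq:linear} is contained in Lemma \ref{lem:small}. Let $d\geq2$ and assume \eqref{eq:linear} in dimension $d-1$. We may suppose that $t=|S||\Sigma|>0$. Take $k=1$ and $l=d-1$, fix $\mu>0$, and set, for $j\in\Z$,
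$$
V_j=\{2^{-j-1}<\alpha\leq2^{-j}\},\qquad U_j=\{\mu2^{-j-1}<\beta\leq\mu2^{-j}\}.
$$
Set also $V_\infty=\{\alpha=0\}$ and $U_\infty=\{\beta=0\}$. As $\alpha$ and $\beta$ are finite almost everywhere, these are partitions up to null sets. For $j\in\Z$ we have, again up to null sets, $U_{<j}=\{\beta>\mu2^{-j}\}$ and $V_{\leq j}=\{2\alpha>2^{-j}\}$, and both sets have finite measure.

By Lemma \ref{lem:small} and the induction hypothesis, the Slicing Lemma applies with $\sigma_\infty=\tau_\infty=0$ and
$$
\sigma_j=B\,2^{-j}\bigl|\{\beta/\mu>2^{-j}\}\bigr|,\qquad
\tau_j=169B\,\mu2^{-j}\bigl|\{2\alpha>2^{-j}\}\bigr|.
$$
By \eqref{eq:layer},
$$
\sum_j(\sigma_j+\tau_j)\leq\frac{2B|\Sigma|}{\mu}+676B\mu|S|.
$$
For $\mu=\frac1{13}\sqrt{|\Sigma|/|S|}$ the right-hand side equals $78B\sqrt t$. Therefore
\begin{equation}\label{eq:main}
C(S,\Sigma)\leq2\exp\bigl(78B\sqrt{|S||\Sigma|}\bigr).
\end{equation}

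It remains to deduce \eqref{eq:linear} in dimension $d$. If $t\leq1/4$, it follows from Lemma \ref{lem:small} (ii). If $t\geq1/4$, then $\sqrt t\leq2t$, and \eqref{eq:compare} and \eqref{eq:main} give
$$
\kappa(S,\Sigma)\leq(4\log2+156B)\,t\leq169B\,t.
$$
This closes the induction, so \eqref{eq:main} holds for every $d\geq2$.\hfill$\Box$

\subsection{Proof of Theorem B}\ \\
In this proof the constants $C$ depend only on the dimension. We establish the following statement by induction on $d\geq1$.

\medskip

\noindent$(H_d)$ {\sl Let $A_1,\ldots,A_d\subset\R$ have measure $1$ and let $0<\delta\leq1$. If $S\subset A_1\times\cdots\times A_d$ satisfies $|S|\leq\delta$ and if $\Sigma\subset\R^d$ has finite measure, then}
$$
\kappa(S,\Sigma)\leq C\bigl(\delta|\Sigma|\log^{\gamma_d}(e/\delta)\bigr)^{1/d}.
$$

\medskip

This implies the theorem. Indeed, by symmetry we may assume that $L(S)\leq L(\Sigma)$, and also that $L(S)$ is finite. Choose a set $T(A_1\times\cdots\times A_d)$ containing $S$, of measure at most $2\varpi(S)$. A linear change of variables, which preserves $|S||\Sigma|$ and $C(S,\Sigma)$, reduces matters to $T=\mathrm{Id}$ and $|A_i|=1$. Then $\delta=|S|$ satisfies $\log(e/\delta)\leq2L(S)$, and we conclude with \eqref{eq:compare}.

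Statement $(H_1)$ is Lemma \ref{lem:small} (iii). Let $d\geq2$, $k=\lfloor d/2\rfloor$ and $l=\lceil d/2\rceil$, and assume $(H_k)$ and $(H_l)$. Write
$$
L=\log(e/\delta),\qquad M=\bigl(\delta|\Sigma|L^{\gamma_d}\bigr)^{1/d}.
$$
If $\delta|\Sigma|\leq1/4$, Lemma \ref{lem:small} (ii) gives $\kappa(S,\Sigma)\leq4M$. We may thus suppose that $\delta|\Sigma|>1/4$, so that $M\geq1/2$.

Let $A'=A_1\times\cdots\times A_k$ and $A''=A_{k+1}\times\cdots\times A_d$. Then $S_v\subset A'$ for all $v$, so $\alpha\leq1$, and $S_v$ is empty for $v\notin A''$. Let $n\geq0$ be the least integer with $2^{-n}\leq\delta$. Then $n+1\leq2L$ and $\log(e2^n)\leq2L$. Fix $\mu>0$. For $0\leq j<n$, define $V_j$ and $U_j$ as in the proof of Theorem A. Complete the partitions with
\begin{align*}
V_n&=\{v\in A'':\ \alpha(v)\leq2^{-n}\},&V_\infty&=\R^l\setminus A'',\\
U_n&=\{\beta\leq\mu2^{-n}\},&U_{-1}&=\{\beta>\mu\},
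\end{align*}
all other parts being empty. By Lemma \ref{lem:small} (i), we can take $\sigma_j=\tau_j=0$ for $j\notin\{0,\ldots,n\}$.

Let $0\leq j\leq n$. We have $U_{<j}=\{\beta>\mu2^{-j}\}$, and $|S_v|\leq2^{-j}$ for $v\in V_j$. By $(H_k)$ we can take
$$
\sigma_j=C\bigl(2^{-j}|U_{<j}|\,L^{\gamma_k}\bigr)^{1/k}.
$$
Next, $V_{\leq j}\subset A''$, and $|\Sigma^u|\leq\mu2^{-j}$ for $u\in U_j$. Apply $(H_l)$ with $\delta_j=\max(|V_{\leq j}|,\delta)$ in place of $\delta$. Since $\log(e/\delta_j)\leq L$, we can take
$$
\tau_j=C\bigl(\mu2^{-j}\delta_j\,L^{\gamma_l}\bigr)^{1/l}.
$$
Now $V_{\leq j}=\{2\alpha>2^{-j}\}$ for $j<n$, while $|V_{\leq n}|=1$. Hence \eqref{eq:layer} gives
$$
\sum_{j=0}^n2^{-j}|U_{<j}|\leq\frac{2|\Sigma|}{\mu},\qquad
\sum_{j=0}^n2^{-j}\delta_j\leq4|S|+2^{-n}+2\delta\leq7\delta.
$$
There are at most $2L$ terms in each sum, so H\"older's inequality yields
$$
\sum_{j=0}^n(\sigma_j+\tau_j)\leq C\left(\frac{L^{\gamma_k+k-1}|\Sigma|}{\mu}\right)^{1/k}+C\bigl(L^{\gamma_l+l-1}\mu\delta\bigr)^{1/l}.
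$$
Since $\gamma_d=\gamma_k+\gamma_l+d-2$, the product of the two expressions in parentheses is $M^d$. Choose $\mu$ so that the first is $M^k$. The second is then $M^l$, and the Slicing Lemma gives $C(S,\Sigma)\leq2e^{CM}$. As $M\geq1/2$, \eqref{eq:compare} yields $\kappa(S,\Sigma)\leq CM$, which is $(H_d)$.\hfill$\Box$

\subsection{Proof of Theorem C}\ \\
Let $K=\max\bigl(1,(ab)^{1/d}\bigr)$. For $1\leq i\leq d$, let $P^{(i)}_j$, $Q^{(i)}_j$ and $T^{(i)}_{j,n}$ be the operators of Section 3 associated with $\ffi_i$, $\psi_i$ and $K$, acting on $L^2(\R^d)$ in the $i$-th variable. Operators acting in different variables commute. For $\mathbf j\in\Z^d$ and $\mathbf n\in\Z_{\geq0}^d$, put
$$
T_{\mathbf j,\mathbf n}=T^{(1)}_{j_1,n_1}\cdots T^{(d)}_{j_d,n_d}.
$$
Applying the Frame Lemma in one variable after the other, we get
\begin{equation}\label{eq:tensor}
\norm{f}^2\leq\sum_{\mathbf j,\mathbf n}\norm{T_{\mathbf j,\mathbf n}f}^2\leq e^{CdK}\norm{f}^2,\qquad f\in L^2(\R^d),
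\end{equation}
together with
\begin{equation}\label{eq:kill}
T_{\mathbf j,\mathbf n}=T_{\mathbf j,\mathbf n}\prod_{i=1}^d\bigl(\mathrm{Id}-P^{(i)}_{j_i}\bigr)
=T_{\mathbf j,\mathbf n}\prod_{i=1}^d\bigl(\mathrm{Id}-Q^{(i)}_{j_i}\bigr).
\end{equation}

Given $f$, define $g=\chi_{S^c}f$, and define $h$ by $\widehat h=\chi_{\Sigma^c}\widehat f$. Fix $\mathbf j$ and let $J=j_1+\cdots+j_d$.

Suppose first that $2^J\geq a$. Then every $x\in S$ satisfies $\ffi_i(x_i)\leq2^{j_i}$ for at least one $i$. The first product in \eqref{eq:kill} therefore annihilates $f-g$, and $T_{\mathbf j,\mathbf n}f=T_{\mathbf j,\mathbf n}g$.

Suppose now that $2^J<a$. Then $\prod_iK2^{-j_i}\geq ab\,2^{-J}>b$, so every $\xi\in\Sigma$ satisfies $\psi_i(\xi_i)\leq K2^{-j_i}$ for at least one $i$. The second product in \eqref{eq:kill} annihilates $f-h$, and $T_{\mathbf j,\mathbf n}f=T_{\mathbf j,\mathbf n}h$.

The lower bound in \eqref{eq:tensor} for $f$ and the upper bound for $g$ and $h$ now give
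$$
\norm{f}^2\leq\sum_{\mathbf j,\mathbf n}\bigl(\norm{T_{\mathbf j,\mathbf n}g}^2+\norm{T_{\mathbf j,\mathbf n}h}^2\bigr)\leq e^{CdK}\bigl(\norm{g}^2+\norm{h}^2\bigr),
$$
which is the desired inequality.\hfill$\Box$

\subsection{Final remarks}\label{sec:rem}\ \\
Let us first compare Theorem B with \eqref{eq:jaming}. Let $S$ be a bounded open set, which is the setting in which $w(S)$ is defined in \cite{Ja}. For $\rho\in SO(d)$, let $A_i(\rho)=\{\scal{x,\rho e_i}:\ x\in S\}$, where $(e_i)$ is the standard basis. Then $S\subset\rho\bigl(A_1(\rho)\times\cdots\times A_d(\rho)\bigr)$, so
$$
\varpi(S)^{1/d}\leq\frac1d\sum_{i=1}^d|A_i(\rho)|.
$$
Averaging over $\rho$ gives $\varpi(S)\leq w(S)^d$. Since $s\log^{\gamma_d}(e/s)$ is bounded on $(0,1]$, we conclude that
$$
(|S||\Sigma|)^{1/d}L(S)^{\gamma_d/d}\leq C_d\bigl(\varpi(S)|\Sigma|\bigr)^{1/d}\leq C_d\,w(S)|\Sigma|^{1/d}.
$$

Finally, let us indicate what is missing for \eqref{eq:conj} when $d\geq3$. Suppose that $|S|$ and $|\Sigma|$ are both of order $N$, and that each is spread evenly over $N$ dyadic values of the measure of its slices, the two ranges of scales being matched. The Slicing Lemma then loses a constant factor at each scale, whatever the dimension of the slices, and gives only $e^{CN}$. Theorem C shows that these losses need not accumulate when the slices are nested. We do not know whether they can accumulate for general sets. For arbitrary sets and $d\geq3$, the best power of $|S||\Sigma|$ in the exponential thus lies between $1/d$ and $1/2$.

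\end{document}
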